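\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hmargin=1in,vmargin=.85in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\BA}{\boldsymbol{A}}\newcommand{\BB}{\boldsymbol{B}}
\newcommand{\BC}{\boldsymbol{C}}\newcommand{\BD}{\boldsymbol{D}}
\newcommand{\BE}{\boldsymbol{E}}\newcommand{\BG}{\boldsymbol{G}}
\newcommand{\BH}{\boldsymbol{H}}\newcommand{\BI}{\boldsymbol{I}}
\newcommand{\BK}{\boldsymbol{K}}\newcommand{\BM}{\boldsymbol{M}}
\newcommand{\BO}{\boldsymbol{O}}\newcommand{\BQ}{\boldsymbol{Q}}
\newcommand{\BR}{\boldsymbol{R}}\newcommand{\BS}{\boldsymbol{S}}
\newcommand{\BU}{\boldsymbol{U}}\newcommand{\BV}{\boldsymbol{V}}
\newcommand{\BW}{\boldsymbol{W}}\newcommand{\BX}{\boldsymbol{X}}
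\newcommand{\BY}{\boldsymbol{Y}}\newcommand{\BZ}{\boldsymbol{Z}}
\newcommand{\BPi}{\boldsymbol{\Pi}}\newcommand{\BXi}{\boldsymbol{\Xi}}
\newcommand{\BGamma}{\boldsymbol{\Gamma}}\newcommand{\BLambda}{\boldsymbol{\Lambda}}
\newcommand{\TH}{\widetilde{\BH}}
\newcommand{\WH}{\widetilde{\BH}}\newcommand{\WM}{\widetilde{\BM}}
\newcommand{\PP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\lag}{\langle}\newcommand{\rag}{\rangle}
\newcommand{\nn}[1]{\|#1\|_{\circ}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\Od}{O}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Lang}{Lang}
\DeclareMathOperator{\KL}{KL}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Optimal Estimation and Uncertainty Quantification for Orthogonal Group Synchronization at Every Signal-to-Noise Ratio}
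\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal group synchronization is the problem of estimating $n$ elements of $\Od(d)$ from noisy measurements of their ratios. Existing confidence regions require a diverging signal-to-noise ratio (SNR). We solve the Gaussian model at every fixed SNR, uniformly in the dimension $d$, and show that it has no statistical-computational gap. If the SNR is at most one, no estimator is asymptotically better than a trivial one. If it exceeds one, a polynomial-time message passing algorithm attains the exact minimax risk and produces, for any fixed set of group elements, asymptotically Gaussian and sufficient statistics. These give explicit confidence regions with finite-sample coverage. Their volume is asymptotically the smallest possible for fixed $d$, and has the optimal exponential rate when $d$ grows. The key step is a proof that the state evolution equation has at most one positive solution for every $d$. We deduce it from the log-concavity of the Bessel function of matrix argument on the positive semidefinite cone.
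\end{abstract}

\section{Introduction}

In orthogonal group synchronization, one wishes to estimate $\BZ_1,\dots,\BZ_n\in\Od(d)$ from noisy versions of $\BZ_i\BZ_j^{\top}$. The problem arises in computer vision, imaging and sensor networks, and it contains $\mathbb{Z}_2$-synchronization as the case $d=1$. The benchmark model is
\begin{equation}\label{eq:model}
\BC=\BZ\BZ^{\top}+\sigma\BW,\qquad \BZ^{\top}=[\BZ_1^{\top},\dots,\BZ_n^{\top}],
\end{equation}
where $\BW\in\RR^{nd\times nd}$ is symmetric, $\BW_{ii}=0$, and the $d\times d$ blocks $\BW_{ij}$, $i<j$, have independent $\mathcal N(0,1)$ entries. The signal-to-noise ratio is
\[
\lambda:=\sigma^{-1}\sqrt{n/d}.
\]

\noindent{\bf MLE and spectral estimator}~~When $\lambda\gtrsim\sqrt d+\sqrt{\log n}$, semidefinite relaxation computes the maximum likelihood estimator (MLE)~\cite{ZB18,L22}. Under the same condition, Zhong and Ling~\cite{ZL24} expanded the MLE and the spectral estimator around the truth, identified the leading error as a skew-symmetric Gaussian matrix, and constructed confidence regions. Their expansion needs every block to be estimated accurately, which is impossible at bounded $\lambda$.

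\smallskip
\noindent{\bf Minimax risk}~~For bounded $d\ge2$ and $\lambda\to\infty$, Gao and Zhang~\cite{GZ23} proved that the minimax squared error is $(1+o(1))\sigma^2d(d-1)/2$. The spectral estimator attains it~\cite{Z24}. Bounded $\lambda$ and growing $d$ are both outside this sharp result.

\smallskip
\noindent{\bf Bounded SNR}~~The top eigenvectors of $\BC$ are correlated with $\BZ$ as soon as $\lambda>1$. In this regime the natural algorithm is approximate message passing (AMP), developed for compact groups by Perry, Wein, Bandeira and Moitra~\cite{PWBM18}; see also the predictions in~\cite{JMR16}. For fixed $d$, the Bayes risk is given by a replica formula~\cite{LM19,YWF24}. That formula selects the global optimizer of a potential, whereas AMP stops at the first stable critical point. The two need not coincide. Deshpande, Abbe and Montanari~\cite{DAM17} proved that they do for $\mathbb Z_2$. Yang, Wee and Fan~\cite{YWF24} described the whole landscape for $\mathrm{SO}(2)$, and for other groups they determined the stability of the trivial critical point. We know of no global analysis for $\Od(d)$ with $d\geq2$. Less is known when $d$ grows. Replica formulas are available for slowly growing rank~\cite{R20,BKR24}, and Li~\cite{Li26} showed, conditionally on the low-degree heuristic, that efficient recovery is impossible for $\lambda<1$ and $d=n^{o(1)}$.

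These results leave the following question open:
\begin{equation}
\text{\em What is the best possible inference at a given SNR, and can it be computed efficiently?}
\end{equation}
We answer it for every fixed $\lambda>0$, with no relation imposed between $d$ and $n$. We find the exact minimax risk, the joint posterior law of finitely many ratios $\BZ_i\BZ_j^{\top}$, and the smallest confidence regions, and we attain all three with one polynomial-time algorithm. In particular, $\lambda=1$ is the information-theoretic threshold in every dimension.

The main new ingredient is a covariance inequality for exponential tilts of the Haar measure on $\Od(d)$. We obtain it by applying Pr\'ekopa's theorem to a known random matrix duality. The inequality shows that the potential has at most one nontrivial critical point. It also gives a dimension-free modulus of continuity for the posterior mean, which is what lets us treat arbitrary $d$. The remaining steps adapt existing ideas: Gaussian conditioning for AMP~\cite{B14,BM11}, and the area arguments of~\cite{MMU08,DAM17}. We do not use the replica formula.

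\subsection{Notation}
Matrices are in boldface. Their Frobenius, operator and nuclear norms are $\|\cdot\|_F$, $\|\cdot\|$ and $\|\cdot\|_*$. For a stack $\BB\in\RR^{pd\times d}$ of $p\geq1$ blocks, we set
\[
\nn{\BB}:=\|\BB\|_F/\sqrt{pd},
\]
and $\BB\approx\BB'$ means that $\nn{\BB-\BB'}\to0$ in probability as $n\to\infty$. The sub-stack indexed by $\Omega\subset[n]$ is $\BB_\Omega$. A standard Gaussian matrix has i.i.d.\ $\mathcal N(0,1)$ entries, and a GOE matrix has off-diagonal variance one. We write $\MI$ for mutual information, $\KL$ for relative entropy, and $\vol$ or $\mathrm d\BO$ for the Haar probability measure. The symbol $\lesssim$ hides a universal constant. Throughout, $\lambda$ is fixed and known, $\theta:=\lambda^2$, and in the main results $o(\cdot)$ refers to $n\to\infty$ \emph{uniformly over $d\geq1$}.

\subsection{Organization}
Section~\ref{s:main} states the main theorems and derives them from three propositions. These are proved in Appendices~\ref{s:bessel}, \ref{s:alg} and~\ref{s:info}.

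\section{Main theorems}\label{s:main}

We first introduce a problem with a single block. For $\BA\in\RR^{d\times d}$, let
\[
F(\BA):=\log\int_{\Od(d)}e^{\lag\BA,\BO\rag}\diff\BO=f(\BA^{\top}\BA),\qquad f(\BX):=\log{}_0F_1(d/2;\BX/4).
\]
Here ${}_0F_1$ is the Bessel function of matrix argument, an entire function of the symmetric matrix $\BX$~\cite[Chapter 7]{M82}. The matrix Langevin law $\Lang(\BA)$ has density $e^{\lag\BA,\BO\rag-F(\BA)}$. Its mean is $\nabla F(\BA)$, and its covariance is the operator $\Sigma(\BA):=\nabla^2F(\BA)$ on $\RR^{d\times d}$.

Let $\BO$ be Haar distributed and let $\BG$ be an independent standard Gaussian matrix. The \emph{channel with parameter $\gamma\ge0$} is the pair $(\BO,\BH)$ with
\begin{equation}\label{eq:channel}
\BH=\gamma\BO+\sqrt{\gamma/d}\,\BG.
\end{equation}
Given $\BH$, the law of $\BO$ is $\Lang(d\BH)$, with mean $\eta(\BH):=\nabla F(d\BH)$. Note that $\|\eta(\BH)\|\le1$ and $\eta(\BO_1\BH\BO_2)=\BO_1\eta(\BH)\BO_2$ for orthogonal $\BO_1,\BO_2$. We apply $\eta$ to stacks block by block. Define
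\[
m_d(\gamma):=d^{-1}\E\|\eta(\BH)\|_F^2,\qquad \kappa_d(\gamma):=d^{-1}\E\|\eta(\BH)\|_*,\qquad \iota_d(\gamma):=d^{-2}\,\MI(\BO;\BH).
\]

\begin{theorem}[\bf Uniqueness of the fixed point]\label{thm:unique}
For every $d\geq1$, the function $m_d(\gamma)/\gamma$ decreases strictly from $1$ to $0$ on $(0,\infty)$. Hence the equation
\begin{equation}\label{eq:fp}
\gamma=\lambda^2m_d(\gamma)
\end{equation}
has no positive solution if $\lambda\le1$, and exactly one if $\lambda>1$.
\end{theorem}

Let $\gamma_*$ be the largest solution of~\eqref{eq:fp}, and put $m_*:=m_d(\gamma_*)$ and $\kappa_*:=\kappa_d(\gamma_*)$. Comparing $\eta(\BH)$ with the linear estimator $\BH/(1+\gamma)$ gives
\begin{equation}\label{eq:linear}
m_d(\gamma)\geq\gamma/(1+\gamma).
\end{equation}
Thus $\kappa_*\geq m_*\geq1-\lambda^{-2}$ for $\lambda>1$, while $\kappa_*=m_*=0$ for $\lambda\le1$.

\medskip
\noindent{\bf The algorithm}~~The output is a stack $\BM\in\RR^{nd\times d}$ together with matrices $\BH_i$ for $i\le\lceil\delta n\rceil$, where $\delta>0$ is a small parameter. If $\lambda\le1$, all of them are zero. Suppose $\lambda>1$, and rescale the data as
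\[
\BY:=\frac{\BC}{\sigma^2d}=\frac{\theta}{n}\BZ\BZ^{\top}+\sqrt{\frac{\theta}{nd}}\,\BW.
\]
Split $[n]$ into consecutive sets $\Omega_3,\Omega_2,\Omega_1$ of size $\lceil\delta n\rceil$ and the remainder $\Omega_0$. Let $\BY^{ab}$ be the submatrix with block rows $\Omega_a$ and block columns $\Omega_b$. We take $\delta$ so small that $\theta_0:=\theta|\Omega_0|/n>1$, and set
\[
a_0:=(\theta_0-1)/\theta,\qquad a_1:=\delta m_d(\theta a_0),\qquad a_2:=\delta m_d(\theta a_1),\qquad\gamma_0:=\theta a_2.
\]
\begin{enumerate}
\item Let the columns of $\BU$ be a uniformly random orthonormal basis of the top $d$-dimensional eigenspace of $\BY^{00}$. Compute
\[
\BB^0=\sqrt{na_0}\,\BU,\qquad\BB^1=\eta(\BY^{10}\BB^0),\qquad\BB^2=\eta(\BY^{21}\BB^1),\qquad\BH^0=\BY^{02}\BB^2.
\]
\item Starting from $\BM^{-1}=0$, iterate for $0\le t\le L:=\lceil\delta^{-3}\rceil$:
\begin{equation}\label{eq:amp}
\begin{aligned}
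\BM^t&=\eta(\BH^t),\qquad\gamma_{t+1}=\gamma_0+\theta_0m_d(\gamma_t),\\
\BH^{t+1}&=\BH^0+\BY^{00}\BM^t-\theta_0(1-m_d(\gamma_t))\BM^{t-1}.
\end{aligned}
\end{equation}
\item Let $\BM$ equal $\BM^L$ on $\Omega_0$ and zero elsewhere. For $i\in\Omega_3$, let $\BH_i=\sum_{j\in\Omega_0}\BY_{ij}\BM_j$.
\end{enumerate}
The passage through $\Omega_1$ and $\Omega_2$ makes the noise in $\BH^0$ independent of $\BY^{00}$. In the results below, $\delta=\delta_n$ is the slowly vanishing sequence of Proposition~\ref{prop:alg}, which depends only on $\lambda$. The running time is polynomial in $n$ and $d$, including the evaluation of $\eta$ and $m_d$ (Section~\ref{ss:compute}).

\subsection{Distributional guarantees}

\subsubsection{Distribution of the estimator and of the posterior}
The next theorem says that inference on finitely many group elements reduces to independent copies of~\eqref{eq:channel}. After relabeling, we may assume that these are the first $k$.

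\begin{theorem}[\bf Gaussian limit and sufficiency]\label{thm:dist}
Fix $\lambda>0$ and $k\geq2$. The following statements hold uniformly over $\BZ\in\Od(d)^{\otimes n}$.
\begin{enumerate}
\item[(a)] There are a random $\BQ\in\Od(d)$ and independent standard Gaussian matrices $\BG_1,\dots,\BG_k$ such that
\begin{equation}\label{eq:dist}
\BH_i=\big(\gamma_*\BZ_i+\sqrt{\gamma_*/d}\,\BG_i\big)\BQ+\BE_i,\qquad\E\nn{\BE_i}^2=o(1),\qquad 1\le i\le k.
\end{equation}
\item[(b)] Let $\pi$ be the posterior law of $(\BZ_i\BZ_j^{\top})_{i,j\le k}$ given $\BC$ under the Haar prior. Let $\widehat\pi$ be the law of $(\BO_i\BO_j^{\top})_{i,j\le k}$ for independent $\BO_i\sim\Lang(d\BH_i)$. Then
\[
\E\,\KL(\pi\,\|\,\widehat\pi)=o(d^2).
\]
\end{enumerate}
\end{theorem}

For fixed $d$, part (b) and Pinsker's inequality give convergence in total variation. For growing $d$, the scale $d^2$ is the order of the dimension of the group. When $\lambda\le1$, the matrices $\BO_i$ are Haar distributed, so the posterior is close to the prior.

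The representation~\eqref{eq:dist} is consistent with~\cite{ZL24}. For large $\lambda$ we have $\gamma_*\sim\lambda^2$, and linearizing the polar factor of the main term gives $(\BI_d+\frac{\sigma}{2\sqrt n}(\BG-\BG^{\top}))\BZ_i\BQ$ with $\BG=\BG_i\BZ_i^{\top}$, the leading term found there.

\subsubsection{Exact minimax risk}
Let $d_F(\BS,\BZ):=\min_{\BO\in\Od(d)}\|\BS-\BZ\BO\|_F$. Let $\PP(\BB)$ be the orthogonal matrix nearest to $\BB$, with ties broken uniformly at random, and let $\PP_n$ apply $\PP$ to each block.

\begin{theorem}[\bf Minimax risk]\label{thm:minimax}
For every fixed $\lambda>0$,
\begin{align}
\inf_{\widehat\BX}\ \sup_{\BZ\in\Od(d)^{\otimes n}}\ \frac{1}{n^2d}\,\E\|\widehat\BX-\BZ\BZ^{\top}\|_F^2&=1-m_*^2+o(1),\label{eq:risk1}\\
\inf_{\BS\in\Od(d)^{\otimes n}}\ \sup_{\BZ\in\Od(d)^{\otimes n}}\ \frac{1}{nd}\,\E\,d_F^2(\BS,\BZ)&=2-2\kappa_*+o(1),\label{eq:risk2}
\end{align}
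where the infima are over all, possibly randomized, estimators. They are attained up to $o(1)$ by $\widehat\BX=\BM\BM^{\top}$ and $\BS=\PP_n(\BM)$.
\end{theorem}

For $\lambda\le1$ the two risks tend to $1$ and $2$, the values for the zero matrix and for a random guess. For $\lambda>1$ they stay below these values, uniformly in $d$.

Several questions remain.
\begin{itemize}
\item Our results give no rate in $n$. For growing $d$, we also do not know whether Theorem~\ref{thm:dist}(b) holds in total variation.
\item We treat Gaussian noise of known variance on the complete graph. Other noise laws and sparse graphs need further arguments.
\item Theorem~\ref{thm:unique} depends on the group. For $\mathrm{SO}(3)$ one has $\E(\Tr\BO)^3=1$, and a Taylor expansion gives $m(\gamma)=\gamma+\gamma^2/2+o(\gamma^2)$, so monotonicity fails. It would be interesting to classify the groups for which it holds.
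\end{itemize}

\noindent{\bf Equivariance}~~If $\BD$ is block diagonal and orthogonal, replacing $\BC$ by $\BD\BC\BD^{\top}$ replaces $\BZ$ by $\BD\BZ$ and preserves the law of the noise. It changes the output, in law, to $\BD\BM$ and $\BD_{ii}\BH_i$. Hence the risk, coverage and expected volume of our procedures do not depend on $\BZ$, nor do the assertions of Theorem~\ref{thm:dist}. A worst-case risk is always at least the corresponding average risk. \emph{In all proofs we therefore take the $\BZ_i$ to be independent and Haar distributed.}

\subsection{Confidence region}
For $k=2$, the density of $\BO_1\BO_2^{\top}$ under $\widehat\pi$ is
\[
\widehat p(\BO)=\exp\big\{F(d\BO^{\top}\BH_1+d\BH_2)-F(d\BH_1)-F(d\BH_2)\big\}.
\]
By equivariance, $T:=d^{-2}\log\widehat p(\BZ_1\BZ_2^{\top})$ has a law that does not depend on $\BZ$, so it can be simulated. For $\alpha\in(0,1)$, let $c_\alpha$ be the largest $c$ with $\mathbb P(T\geq c)\geq1-\alpha$, and define
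\[
\mathrm{CR}_{1-\alpha}:=\{\BO\in\Od(d):d^{-2}\log\widehat p(\BO)\geq c_\alpha\}.
\]

\begin{corollary}[\bf Optimal confidence region]\label{cor:cr}
Fix $\lambda>1$ and $\alpha\in(0,1)$. For every $\BZ$, the region $\mathrm{CR}_{1-\alpha}$ contains $\BZ_1\BZ_2^{\top}$ with probability at least $1-\alpha$. Any other region $\mathrm{CR}'$ with this property satisfies
\[
\sup_{\BZ}\E\vol(\mathrm{CR}_{1-\alpha})\le e^{o(d^2)}\sup_{\BZ}\E\vol(\mathrm{CR}').
\]
For fixed $d$, the factor on the right is $1+o(1)$.
\end{corollary}

\begin{proof}[\bf Proof of Corollary~\ref{cor:cr}]
Coverage holds by the definition of $c_\alpha$. Let $p>0$ be the posterior density of $\BZ_1\BZ_2^{\top}$ and put $T':=d^{-2}\log p(\BZ_1\BZ_2^{\top})$. Since $\int p\,(\log(\widehat p/p))_+\le\frac12\|p-\widehat p\|_{L^1}$, Theorem~\ref{thm:dist}(b) and Pinsker's inequality give $\E|T-T'|=o(1)$. If $\mathcal E$ is the event that $\mathrm{CR}'$ covers $\BZ_1\BZ_2^{\top}$, then
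\begin{equation}\label{eq:volume}
\E\vol(\mathrm{CR}')=\E[e^{-d^2T'};\mathcal E],\qquad\mathbb P(\mathcal E)\geq1-\alpha.
\end{equation}
The map $\BH\mapsto d^{-2}F(d\BH)$ is $1$-Lipschitz for $\nn{\cdot}$. So~\eqref{eq:dist} gives $\E|T-\widetilde T|=o(1)$, where
\[
\widetilde T:=d^{-2}\big(F(d\BK_1+d\BK_2)-F(d\BK_1)-F(d\BK_2)\big),\qquad\BK_i:=\gamma_*\BI_d+\sqrt{\gamma_*/d}\,\BZ_i^{\top}\BG_i.
\]
By passing to subsequences, it suffices to consider two cases.

If $d\to\infty$, the Gaussian Poincar\'e inequality gives $\mathrm{Var}(\widetilde T)=O(d^{-2})$. Hence $T'-c_\alpha\to0$ in probability, and~\eqref{eq:volume} is at least $e^{-d^2(c_\alpha+o(1))}$. On the other hand, $\vol(\mathrm{CR}_{1-\alpha})\le e^{-d^2c_\alpha}$ because $\widehat p$ is a density.

If $d$ is constant, $\widetilde T$ is a real analytic function of a Gaussian vector. It is not constant, being zero when $\BK_1=0$ and positive when $\BK_1=\BK_2\ne0$. Its law therefore has no atoms and its support is an interval, so $c_\alpha$ converges to its $\alpha$-quantile $c$. The expectation in~\eqref{eq:volume} is smallest when $\mathcal E$ is an upper level set of $T'$, so its lower limit is at least $v:=\E[e^{-d^2\widetilde T};\widetilde T\geq c]>0$. Finally, $\widehat p$ is bounded below on $\mathrm{CR}_{1-\alpha}$ and $\E\|p-\widehat p\|_{L^1}\to0$. Therefore
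\[
\E\vol(\mathrm{CR}_{1-\alpha})=\E\int_{\mathrm{CR}_{1-\alpha}}\frac{p}{\widehat p}\diff\BO+o(1)=\E[e^{-d^2T};T\geq c_\alpha]+o(1)\to v.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}: uniqueness of the fixed point}\label{ss:unique}

For $d=1$, the theorem follows quickly from the fact that tilting decreases the variance. This fails for $d\geq2$: a strong field on all but one of the diagonal entries raises the variance of the last from $1/d$ to nearly $1$. The following inequality is the substitute.

\begin{proposition}[\bf Log-concavity and covariance inequality]\label{prop:concave}
The function $f$ is concave on the positive semidefinite cone. The matrix $\BR=\BR(\BA):=2\nabla f(\BA^{\top}\BA)$ satisfies $\BR\succeq0$, $\Tr\BR\le1$, $\nabla F(\BA)=\BA\BR$, and
\begin{equation}\label{eq:cov}
\lag\BB,\Sigma(\BA)\BB\rag\le\lag\BB,\BB\BR\rag\qquad\text{for all }\BA,\BB\in\RR^{d\times d}.
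\end{equation}
\end{proposition}

\begin{proof}[\bf Proof of Theorem~\ref{thm:unique}]
Put $\tau=d\gamma$ and $\BA=d\BH=\tau\BO+\sqrt\tau\,\BG$. If we realize the noise as a Brownian motion in $\tau$, then $\nabla F(\BA)$ is a martingale with diffusion coefficient $\Sigma(\BA)$. By It\^o's isometry,
\begin{equation}\label{eq:mprime}
m_d'(\gamma)=\E\Tr(\Sigma^2).
\end{equation}
We now find a matching expression for $m_d(\gamma)/\gamma$.

All scalar quantities below depend only on the singular values of $\BA$, so we compute them at $\BA=\diag(s_i)$ with $s_i>0$. By invariance under sign changes, $\nabla F=\diag(u_i)$ and $\BR=\diag(r_i)$ with $u_i=r_is_i\in[0,1]$. Set $\rho:=\Tr\BR$ and $\cR\BB:=(\BR\BB+\BB\BR)/2$. The law $\Lang(\BA)$ is invariant under transposition, so~\eqref{eq:cov}, applied to $\BB$ and $\BB^{\top}$, yields
\begin{equation}\label{eq:order}
0\preceq\Sigma\preceq\cR.
\end{equation}
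The variances of the entries in row $i$, or in column $i$, sum to $1-u_i^2$. Hence $\Tr(\Sigma\cR)=\rho-\sum_ir_iu_i^2$.

Consider the smooth equivariant vector field $\BV(\BA):=\BA\BR^2$, which equals $\nabla F\,\BA^{-1}\nabla F$ for invertible $\BA$. Its derivative at $\diag(s_i)$ is $\BB\mapsto2\cR(\Sigma\BB)-\BR\BB\BR$, which is uniformly bounded. Therefore
\[
\dv\BV=2\Tr(\Sigma\cR)-\rho^2,\qquad\lag\nabla F,\BV\rag=\rho-\Tr(\Sigma\cR),\qquad\lag\BA,\BV\rag=\|\nabla F\|_F^2.
\]
Gaussian integration by parts and $\E[\BO\mid\BA]=\nabla F$ give $\E\lag\BA,\BV\rag=\tau\,\E[\lag\nabla F,\BV\rag+\dv\BV]$. The left side equals $d\,m_d(\gamma)$. Dividing by $\tau$ and subtracting~\eqref{eq:mprime}, we obtain
\begin{equation}\label{eq:key}
\frac{m_d(\gamma)}{\gamma}-m_d'(\gamma)=\E\big[\rho(1-\rho)\big]+\E\Tr\big(\Sigma(\cR-\Sigma)\big).
\end{equation}
The second term is nonnegative by~\eqref{eq:order}. For the first, note that $\rho\in[0,1]$ is continuous in $\BA$, equals $1$ at $\BA=0$ (where $\Sigma$ is $1/d$ times the identity), and is at most $\sum_i1/s_i$. So $0<\rho<1$ on a nonempty open set, and the first term is positive. Thus $m_d(\gamma)/\gamma$ is strictly decreasing. Its limits at $0$ and $\infty$ follow from $m_d'(0)=1$ and $m_d\le1$.
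\end{proof}

\subsection{Proof of Theorems~\ref{thm:dist} and~\ref{thm:minimax}: optimality of the algorithm}\label{ss:optimal}

A statement holds uniformly in $d$ if every sequence of pairs $(n,d)$ with $n\to\infty$ has a subsequence along which it holds. By Lemma~\ref{lem:compact}, we may therefore assume that $m_d\to m$ locally uniformly, where $m$ is strictly increasing and $m(\gamma)/\gamma$ is strictly decreasing. The I-MMSE identity~\cite{GSV05} states that the derivative of $\MI(\BX;\sqrt s\BX+\BG)$ in $s$ is half the minimum mean squared error. It gives $\iota_d'=(1-m_d)/2$, so $\iota_d\to\iota$ with $\iota'=(1-m)/2$.

For $t\in[0,1]$, let $g(t,\theta)$ be the largest solution of
\begin{equation}\label{eq:fpt}
\gamma=\theta t+\theta(1-t)m(\gamma).
\end{equation}
The right side divided by $\gamma$ is strictly decreasing. So there is at most one positive solution, and $g$ depends continuously on $(t,\theta,m)$. In particular, $\gamma_*\to g(0,\theta)$.

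\begin{proposition}[\bf Output of the algorithm]\label{prop:alg}
Let $\lambda>1$. There is a sequence $\delta_n\to0$, depending only on $\lambda$, for which the following holds. There are a random $\BQ\in\Od(d)$ and, on an enlarged probability space, a stack $\WH$ such that the pairs $(\BZ_i,\WH_i)$ are independent channels with parameter $\gamma_*$ and
\[
\BM\BQ^{\top}\approx\eta(\WH).
\]
Moreover, \eqref{eq:dist} holds with this $\BQ$.
\end{proposition}

By the law of large numbers (Lemma~\ref{lem:lln}), it follows that for deterministic sets $\Omega\subset[n]$,
\begin{equation}\label{eq:overlap}
\frac{\BZ_\Omega^{\top}\BM_\Omega}{n}\approx\frac{|\Omega|}{n}m_*\BQ,\qquad\frac{\BM^{\top}\BM}{n}\approx m_*\BI_d,\qquad\frac1{nd}\sum_{i=1}^n\E\|\BM_i\|_*=\kappa_*+o(1).
\end{equation}
For $\lambda\le1$, both~\eqref{eq:dist} and~\eqref{eq:overlap} are trivial. The matching lower bounds concern
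\[
e_n(\theta):=\E\nn{\BZ_1\BZ_2^{\top}-\E[\BZ_1\BZ_2^{\top}\mid\BC]}^2,\qquad j_n(t):=d^{-2}\,\MI(\BZ_n;\BC,\BZ_1,\dots,\BZ_{\lfloor tn\rfloor}).
\]

\begin{proposition}[\bf Information in the data]\label{prop:info}
For every $\theta>0$ and $t\in(0,1)$, we have $e_n(\theta)=1-m_*^2+o(1)$ and $j_n(t)\to\iota(g(t,\theta))$.
\end{proposition}

We will use the following identity twice. Let $\ell(\BO,\BH):=d\lag\BH,\BO\rag-F(d\BH)$. If $\BK_1,\dots,\BK_k$ are functions of an observation $\mathcal D$, then
\begin{equation}\label{eq:variational}
\E\,\KL\Big(\mathrm{Law}(\BZ_1,\dots,\BZ_k\mid\mathcal D)\,\Big\|\,\bigotimes_{i\le k}\Lang(d\BK_i)\Big)=\MI(\BZ_1,\dots,\BZ_k;\mathcal D)-\sum_{i\le k}\E\,\ell(\BZ_i,\BK_i).
\end{equation}
Here $d^{-2}\ell(\BO,\cdot)$ is $2$-Lipschitz for $\nn{\cdot}$, and its mean in the channel with parameter $\gamma$ is $\iota_d(\gamma)$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:dist}]
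Part (a) is contained in Proposition~\ref{prop:alg}. For (b), fix $t\in(0,1)$ and let $\Omega=\{k+1,\dots,\lfloor tn\rfloor\}$. Let $\mathcal D$ consist of $\BC$, $\BZ_\Omega$ and the independent randomization of our procedures. By the chain rule and exchangeability,
\[
\MI(\BZ_1,\dots,\BZ_k;\mathcal D)\le kd^2j_n(t).
\]
Put $\widehat\BQ:=\PP(\BZ_\Omega^{\top}\BM_\Omega)$ and $\BK_i:=\BH_i\widehat\BQ^{\top}$. If $\lambda>1$, then~\eqref{eq:overlap} and the inequality $\nn{\PP(\BB)-\BQ}\le2\nn{\BB-\BQ}$ show that $\widehat\BQ\approx\BQ$. The moments of $\|\BH_i\|$ are bounded by Lemma~\ref{lem:fresh}, so~\eqref{eq:dist} gives $d^{-2}\E\,\ell(\BZ_i,\BK_i)\to\iota(g(0,\theta))$. This also holds for $\lambda\le1$, when both sides vanish. Hence the left side of~\eqref{eq:variational} is at most
\[
kd^2\big[\iota(g(t,\theta))-\iota(g(0,\theta))+o(1)\big].
\]
Passing to the ratios $\BZ_i\BZ_j^{\top}$ does not increase the divergence, and it maps the product Langevin law to $\widehat\pi$, whatever the value of $\widehat\BQ$. Since $\widehat\pi$ does not involve $\BZ_\Omega$, convexity of $\KL$ lets us average over $\BZ_\Omega$. The same bound thus holds for $\E\,\KL(\pi\|\widehat\pi)$. Now let $t\to0$.
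\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:minimax}]
By~\eqref{eq:overlap} and $\|\BM\|\le\sqrt n$,
\begin{equation}\label{eq:upper}
\frac{\E\|\BZ\BZ^{\top}-\BM\BM^{\top}\|_F^2}{n^2d}=1-2\,\E\nn{\BZ^{\top}\BM/n}^2+\E\nn{\BM^{\top}\BM/n}^2=1-m_*^2+o(1).
\end{equation}
The Bayes risk is $(1-1/n)e_n(\theta)$, so Proposition~\ref{prop:info} proves~\eqref{eq:risk1}. By Pythagoras' theorem, the posterior mean $\BX:=\E[\BZ\BZ^{\top}\mid\BC]$ then satisfies $\E\|\BX-\BM\BM^{\top}\|_F^2=o(n^2d)$.

Let $\BLambda:=\BI-\BM\BM^{\top}/(nm_*)$ if $\lambda>1$, and $\BLambda:=\BI$ otherwise. Its operator norm is bounded, and~\eqref{eq:overlap} gives $\BLambda\BM\approx0$ and $\BZ-\BLambda\BZ\approx\BM\BQ^{\top}$. Any estimator $\BS\in\Od(d)^{\otimes n}$ has $\|\BS\BS^{\top}\|_F=n\sqrt d$, so
\[
\E\nn{(\BLambda\BZ)^{\top}\BS/n}^2=\frac{\E\lag\BLambda\BX\BLambda,\BS\BS^{\top}\rag}{n^2d}\le\frac{\E\|\BLambda\BX\BLambda\|_F}{n\sqrt d}=o(1).
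\]
Therefore $\BZ^{\top}\BS/n\approx\BQ\BM^{\top}\BS/n$, uniformly over estimators. Since $\|\BB\|_*\le d\nn{\BB}$ for a single block,
\[
\frac{\E\,d_F^2(\BS,\BZ)}{nd}=2-\frac{2\,\E\|\BZ^{\top}\BS\|_*}{nd}=2-\frac{2\,\E\|\BM^{\top}\BS\|_*}{nd}+o(1).
\]
Finally, $\|\BM^{\top}\BS\|_*\le\sum_i\|\BM_i\|_*$, with equality for $\BS=\PP_n(\BM)$. Together with~\eqref{eq:overlap}, this proves~\eqref{eq:risk2}.
\end{proof}

\appendix

\section{The Bessel function of matrix argument}\label{s:bessel}

\subsection{Supporting lemmas}
For $N\geq1$, let $w$ be the probability density on $(0,\infty)^N$ proportional to $\prod_{a<b}(y_a-y_b)^4e^{-\sum_ay_a}$, and define
\begin{equation}\label{eq:pN}
p_N(\BX):=\int\prod_{a=1}^N\det(\BX+y_a\BI_d)\,w(y)\diff y.
\end{equation}
The next identity belongs to a known family of dualities for Selberg-type integrals; see Kaneko~\cite{K93} and the survey~\cite{F25}. We include a direct proof.

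\begin{lemma}\label{lem:duality}
If $\BG$ is a $d\times d$ standard Gaussian matrix, then $p_N(\BA^{\top}\BA)=\E\det(\BA+\BG)^{2N}$.
\end{lemma}
\begin{proof}
Both sides are polynomials in $\BA$ with top homogeneous part $\det(\BA)^{2N}$. By the heat equation and homogeneity, the right side solves
\begin{equation}\label{eq:hermite}
\Delta P+\lag\BA,\nabla P\rag=2Nd\,P.
\end{equation}
Comparing top homogeneous parts shows that a nonzero polynomial solution has degree $2Nd$. So it suffices to prove that the left side also solves~\eqref{eq:hermite}.

On functions of the singular values, $\Delta=\sum_i\partial_{s_i}^2+\sum_{i\neq j}(s_i\partial_{s_i}-s_j\partial_{s_j})/(s_i^2-s_j^2)$. In the variables $x_i=s_i^2$, equation~\eqref{eq:hermite} therefore reads $\sum_iD_iP=0$, where
\[
D_i:=2x_i\partial_i^2+\partial_i+\sum_{j\neq i}\frac{x_i\partial_i-x_j\partial_j}{x_i-x_j}+x_i\partial_i-N.
\]
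Put $\Psi:=\prod_{j,a}(x_j+y_a)$ and $h_{ia}:=(x_i+y_a)^{-1}$. We have
\[
\frac{x_ih_{ia}-x_jh_{ja}}{x_i-x_j}=y_ah_{ia}h_{ja},\qquad\frac{y_ah_{ia}-y_bh_{ib}}{y_a-y_b}=x_ih_{ia}h_{ib},\qquad x_ih_{ia}-1=-y_ah_{ia}.
\]
Consequently,
\begin{align*}
\frac{D_i\Psi}{\Psi}&=2x_i\sum_{a\neq b}h_{ia}h_{ib}+\sum_ah_{ia}\Big(1+y_a\sum_{j\ne i}h_{ja}-y_a\Big)\\
&=\sum_ah_{ia}\Big(1+y_a\sum_{j\ne i}h_{ja}-y_a+\sum_{b\neq a}\frac{4y_a}{y_a-y_b}\Big)=\frac{1}{\Psi w}\sum_a\partial_{y_a}\big(y_ah_{ia}\Psi w\big).
\end{align*}
The function $y_ah_{ia}\Psi w$ vanishes at $y_a=0$ and at infinity. Hence $D_i\int\Psi w\diff y=0$.
\end{proof}

\begin{lemma}\label{lem:limit}
For all $\BA$ and $N$,
\[
\Big|\log\frac{p_N(\BA^{\top}\BA/(2N))}{p_N(0)}-F(\BA)\Big|\lesssim\|\BA\|_*\sqrt{\frac dN}+\frac{\|\BA\|_*^2}{N}.
\]
\end{lemma}
\begin{proof}
Let $\E'$ denote expectation under the standard Gaussian law reweighted by $\det(\BG)^{2N}$. By Lemma~\ref{lem:duality} and a Gaussian shift, the ratio equals
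\[
e^{-\|\BA\|_F^2/(4N)}\,\E'e^{\lag\BA,\BG\rag/\sqrt{2N}}.
\]
Under $\E'$, the polar decomposition $\BG=\sqrt{2N}\,\BO\BK$ has $\BO$ Haar and independent of $\BK$, and $2N\BK^2$ is Wishart with $2N+d$ degrees of freedom. The last expectation is thus $\E'e^{F(\BA\BK)}$, and $|F(\BA\BK)-F(\BA)|\le\|\BA\|_*\|\BK-\BI_d\|$. The singular values of a $p\times d$ standard Gaussian matrix, $p\ge d$, lie within $\sqrt d+t$ of $\sqrt p$ with probability at least $1-2e^{-t^2/2}$~\cite{DS01}. So $\sqrt{2N}\|\BK-\BI_d\|\le2\sqrt d+t$ with this probability. Integrating the tail gives the upper bound, and Jensen's inequality gives the lower bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:concave}}
\begin{proof}[\bf Proof of Proposition~\ref{prop:concave}]
Up to the factor $N!$, we may restrict the integral~\eqref{eq:pN} to the convex set $0<y_1<\dots<y_N$. For $\BX\succeq0$, the integrand is then jointly log-concave in $(\BX,y)$. Marginals of log-concave functions are log-concave~\cite{P73}, so $\log p_N$ is concave. Clearly $p_N$ is nondecreasing in the semidefinite order. The substitution $y_a\mapsto y_a-t$ also gives
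\[
p_N(\BX+t\BI_d)\le e^{Nt}p_N(\BX),\qquad t\geq0.
\]
Let $N\to\infty$ in Lemma~\ref{lem:limit}. We find that $f$ is concave and nondecreasing, and that $f(\BX+t\BI_d)\le f(\BX)+t/2$. Thus $\BR\succeq0$ and $\Tr\BR\le1$. Differentiating $F(\BA)=f(\BA^{\top}\BA)$ gives $\nabla F=\BA\BR$ and, with $\BE=\BA^{\top}\BB+\BB^{\top}\BA$,
\[
\lag\BB,\Sigma\BB\rag=\nabla^2f[\BE,\BE]+\lag\BB,\BB\BR\rag\le\lag\BB,\BB\BR\rag.\qedhere
\]
\end{proof}

\subsection{Estimates that are uniform in the dimension}

\begin{lemma}\label{lem:holder}
For any two stacks $\BH,\BH'$ of the same size, $\nn{\eta(\BH)-\eta(\BH')}^3\le4\nn{\BH-\BH'}$.
\end{lemma}
\begin{proof}
By Jensen's inequality it suffices to treat one block. Put $\BB=d(\BH-\BH')$ and $\BD=\eta(\BH)-\eta(\BH')$. Then $\BD=\overline\Sigma\BB$, where $\overline\Sigma\succeq0$ is the average of $\Sigma$ over a segment. For orthogonal $\BO$, Proposition~\ref{prop:concave} gives $\lag\BO,\overline\Sigma\BO\rag\le1$. By Cauchy--Schwarz, $\lag\BO,\BD\rag^2\le\lag\BB,\BD\rag$, and hence $\|\BD\|_*^2\le\|\BB\|_F\|\BD\|_F$. Since $\|\BD\|\le2$, we also have $\|\BD\|_F^2\le2\|\BD\|_*$. Therefore $\|\BD\|_F^3\le4\|\BB\|_F$, which is the claim.
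\end{proof}

\begin{lemma}\label{lem:compact}
Every sequence of dimensions has a subsequence along which $m_d$ converges locally uniformly to a function $m$ such that $m$ is strictly increasing and $m(\gamma)/\gamma$ decreases strictly from $1$ to $0$.
\end{lemma}
\begin{proof}
We have $\E\Tr\Sigma=d(1-m_d)$. So~\eqref{eq:mprime}, Cauchy--Schwarz and~\eqref{eq:key} give
\begin{equation}\label{eq:mbounds}
(1-m_d)^2\le m_d'\le m_d(\gamma)/\gamma\le1.
\end{equation}
If $d$ is constant along a subsequence, we are done by Theorem~\ref{thm:unique}, since $m_d<1$. Otherwise, by the Arzel\`a--Ascoli theorem we may assume $d\to\infty$ and $m_d\to m$. In view of~\eqref{eq:linear} and~\eqref{eq:mbounds}, only the two strictness claims need proof.

We use the notation of Section~\ref{ss:unique}, with $s_1>\dots>s_d>0$. For $i<j$, let $\BK=\boldsymbol e_i\boldsymbol e_j^{\top}-\boldsymbol e_j\boldsymbol e_i^{\top}$. Differentiating $\nabla F(e^{t\BK}\BA e^{t\BK})=e^{t\BK}\nabla F(\BA)e^{t\BK}$ shows that $\BK$ is an eigenvector of $\Sigma$ and of $\cR-\Sigma$, with respective eigenvalues
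\[
a_{ij}=\frac{u_i+u_j}{s_i+s_j},\qquad b_{ij}=\frac{(r_j-r_i)(s_i-s_j)}{2(s_i+s_j)}.
\]
By~\eqref{eq:order}, $r_j\geq r_i$. Since $F$ is convex and symmetric in $s$, we also have $u_i\geq u_j$, that is, $(s_i-s_j)(r_i+r_j)\geq(s_i+s_j)(r_j-r_i)$. Hence $(r_i+r_j)b_{ij}\geq(r_i-r_j)^2/2$. Moreover, $a_{ij}\geq(r_i+r_j)s_j/(2s_i)\geq(r_i+r_j)s_i^2s_j^2/(2\|\BA\|^4)$. Lagrange's identity now gives
\begin{equation}\label{eq:slack}
\Tr\big(\Sigma(\cR-\Sigma)\big)\geq\sum_{i<j}a_{ij}b_{ij}\geq\sum_{i<j}\frac{(u_is_j-u_js_i)^2}{4\|\BA\|^4}=\frac{\nn{\BH}^2\nn{\eta(\BH)}^2-d^{-2}\lag\BH,\eta(\BH)\rag^2}{4\|\BH\|^4}.
\end{equation}

As $d\to\infty$, we have $\|\BH\|\le\gamma+2\sqrt\gamma+o(1)$ in probability. Also $\nn{\BH}^2\to\gamma^2+\gamma$ and $d^{-1}\lag\BH,\eta(\BH)\rag=\E[d^{-1}\lag\BH,\BO\rag\mid\BH]\to\gamma$ in $L^2$. Put $y(\gamma)=m(\gamma)/\gamma$. By~\eqref{eq:key}, \eqref{eq:slack} and Fatou's lemma, for $0<\gamma_1<\gamma_2$,
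\[
y(\gamma_1)-y(\gamma_2)\geq\int_{\gamma_1}^{\gamma_2}\frac{\gamma\,((1+\gamma)y(\gamma)-1)}{4(\gamma+2\sqrt\gamma)^4}\diff\gamma.
\]
The integrand is nonnegative by~\eqref{eq:linear}. If $y$ were constant on an interval, it would equal $1/(1+\gamma)$ there, a contradiction. So $y$ is strictly decreasing.

Finally, $\Tr\Sigma\geq\sum_{i<j}a_{ij}\geq(d-1)\nn{\eta(\BH)}^2/(2\|\BH\|)$. In the limit this gives $1-m\geq m/(2\gamma+4\sqrt\gamma)$. Hence $m<1$, and $m$ is strictly increasing by~\eqref{eq:mbounds}.
\end{proof}

\subsection{Evaluating the posterior mean}\label{ss:compute}
By Lemma~\ref{lem:limit}, computing $F(\BA)$ to accuracy $\epsilon$ reduces to two integrals~\eqref{eq:pN} with $N$ polynomial in $d$, $\|\BA\|$ and $1/\epsilon$. The integrand is explicit and log-concave on the ordered region. On the ball of radius $1/4$ around $(1,\dots,N)$, its logarithm is within a polynomial of its maximum, and its mass beyond a polynomial radius is negligible. Such integrals can be approximated within a factor $1+\epsilon$ in randomized polynomial time~\cite{LV06}. Since $\|\Sigma\|\le1$ by Proposition~\ref{prop:concave}, finite differences in the singular values then give $\eta$, and Monte Carlo averaging gives $m_d$. This implementation is equivariant. By Lemma~\ref{lem:holder}, errors of size $1/n$ in these evaluations do not affect any relation $\approx$ below.

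\section{Proof of Proposition~\ref{prop:alg}}\label{s:alg}

We work along a subsequence as in Section~\ref{ss:optimal}. Until the last step, $\delta$ and the number of iterations are fixed, and scalar parameters may depend on $n$ provided that they converge. Adding independent diagonal blocks turns $\BW$ into a GOE matrix and changes $\overline\BW:=\BW/\sqrt{nd}$ by $O((\sqrt d+\sqrt{\log n})/\sqrt{nd})=o(1)$ in operator norm, in probability. In Lemmas~\ref{lem:spectral} and~\ref{lem:se}, we may therefore compute as if $\BW$ were GOE. Recall that $\|\overline\BW\|\to2$ in probability.

\subsection{Supporting lemmas}

\begin{lemma}\label{lem:lln}
Let $\BX_1,\dots,\BX_n$ be i.i.d.\ $d\times d$ matrices with $\E\nn{\BX_1}^2=O(1)$, whose law is invariant under orthogonal conjugation. Then $n^{-1}\sum_{i\in\Omega}\BX_i\approx\frac{|\Omega|}{nd}(\E\Tr\BX_1)\BI_d$ for deterministic $\Omega\subset[n]$.
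\end{lemma}
\begin{proof}
The mean of $\BX_1$ commutes with $\Od(d)$, so it is scalar. The mean squared error in $\nn{\cdot}$ is $O(1/n)$.
\end{proof}

In the channel~\eqref{eq:channel}, the lemma applies to $\BO^{\top}\eta(\BH)$ and $\eta(\BH)^{\top}\eta(\BH)$, both of which have mean $m_d(\gamma)\BI_d$.

\begin{lemma}\label{lem:fresh}
Let $\Omega,\Omega'\subset[n]$ be disjoint. Let $\mathcal G$ be generated by $\BZ$, by the noise blocks other than those between $\Omega$ and $\Omega'$, and by independent randomization. Suppose that $\BB$ and $\BQ\in\Od(d)$ are $\mathcal G$-measurable and that, for some $a>0$,
\begin{equation}\label{eq:calibrated}
\BZ_\Omega^{\top}\BB/n\approx a\BQ,\qquad\BB^{\top}\BB/n\approx a\BI_d.
\end{equation}
Then $\BY_{\Omega'\Omega}\BB\BQ^{\top}\approx\theta a\BZ_{\Omega'}+\sqrt{\theta a/d}\,\BG$, where $\BG$ is standard Gaussian and independent of $\mathcal G$. If $\|\BB\|\le\sqrt n$, then the operator norm of each block of $\BY_{\Omega'\Omega}\BB$ has bounded moments of every order, and the approximation also holds in mean square.
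\end{lemma}
\begin{proof}
Write $\BB\BQ^{\top}=\sqrt n\,\BU\BK$, where $\BU$ has orthonormal columns and $\BK\succeq0$. Given $\mathcal G$, the matrix $\BG:=\BW_{\Omega'\Omega}\BU$ is standard Gaussian, and
\[
\BY_{\Omega'\Omega}\BB\BQ^{\top}=\theta\BZ_{\Omega'}\big(\BZ_\Omega^{\top}\BB\BQ^{\top}/n\big)+\sqrt{\theta/d}\,\BG\BK.
\]
From $\BK^2\approx a\BI_d$ we get $\BK\approx\sqrt a\,\BI_d$. The conditional mean of $\nn{\BG(\BK-\sqrt a\BI_d)}^2/d$ equals $\nn{\BK-\sqrt a\BI_d}^2$, which proves the first claim. If $\|\BB\|\le\sqrt n$, the $i$-th block has norm at most $\theta+\sqrt{\theta/d}\,\|\BG_i\|$, which proves the rest.
\end{proof}

The next lemma is the usual eigenvector transition~\cite{BGN11}, in a form that allows any rank.

\begin{lemma}\label{lem:spectral}
Let $\lambda>1$, and let the columns of $\BU$ be an orthonormal basis of the top $d$-dimensional eigenspace of $\BY$. Then $\BZ^{\top}\BU/\sqrt n\approx\sqrt{1-\lambda^{-2}}\,\BQ$ with $\BQ=\PP(\BZ^{\top}\BU)$.
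\end{lemma}
\begin{proof}
Put $z=\lambda+1/\lambda>2$, $\BGamma=(z\BI-\overline\BW)^{-1}$ and $\overline\BZ=\BZ/\sqrt n$. The eigenvectors of a GOE matrix are Haar distributed. Given its eigenvalues, each entry of $\overline\BZ^{\top}\BGamma^j\overline\BZ$ thus has variance $O(\|\BGamma\|^{2j}/(nd))$. Summing over the $d^2$ entries and using the semicircle law, we get
\[
\overline\BZ^{\top}\BGamma\overline\BZ\approx\lambda^{-1}\BI_d,\qquad\overline\BZ^{\top}\BGamma^2\overline\BZ\approx(\lambda^2-1)^{-1}\BI_d.
\]
So $\BV:=\sqrt{\lambda^2-1}\,\BGamma\overline\BZ$ has bounded operator norm, $\BV^{\top}\BV\approx\BI_d$, and $\overline\BZ^{\top}\BV\approx\sqrt{1-\lambda^{-2}}\,\BI_d$. Moreover,
\[
(\BY/\lambda-z\BI)\BV=\sqrt{\lambda^2-1}\;\overline\BZ\,(\lambda\overline\BZ^{\top}\BGamma\overline\BZ-\BI_d)
\]
has Frobenius norm $o(\sqrt d)$ in probability. By Weyl's inequality, all but the top $d$ eigenvalues of $\BY/\lambda$ are at most $2+o(1)$. Hence $\|\BV-\BU\BU^{\top}\BV\|_F=o(\sqrt d)$. It follows that $\BK:=\BU^{\top}\BV$ satisfies $\BK^{\top}\BK\approx\BI_d$, so $\BK\approx\PP(\BK)$, and that $\overline\BZ^{\top}\BU\BK\approx\sqrt{1-\lambda^{-2}}\,\BI_d$. Thus $\overline\BZ^{\top}\BU\approx\sqrt{1-\lambda^{-2}}\,\PP(\BK)^{\top}$, which forces $\PP(\BK)^{\top}\approx\BQ$.
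\end{proof}

\begin{lemma}[\bf State evolution in any dimension]\label{lem:se}
Let $\theta>0$ and $\gamma_0>0$, and run~\eqref{eq:amp} with $(\BY,\theta)$ in place of $(\BY^{00},\theta_0)$. Suppose that
\[
\BH^0\BQ^{\top}\approx\WH^0:=\gamma_0\BZ+\sqrt{\gamma_0/d}\,\BG,
\]
where $\BG$ is standard Gaussian and independent of $(\BZ,\BW)$, and $\BQ$ is any random orthogonal matrix. Then for fixed $L$, on an enlarged probability space, $\BH^L\BQ^{\top}\approx\WH^L$, where the pairs $(\BZ_i,\WH_i^L)$ are independent channels with parameter $\gamma_L$.
\end{lemma}
\begin{proof}
We first construct the ideal iterates, and then a noise matrix for which they approximately solve~\eqref{eq:amp}.

\smallskip\noindent{\bf Ideal iterates.} Write $q_t=m_d(\gamma_t)$, $q_{-1}=0$ and $b_t=q_t-q_{t-1}$. Since $\gamma_{t+1}-\gamma_t=\theta b_t$ and $m$ is strictly increasing, each $b_t$ has a positive limit. With new independent standard Gaussian stacks $\BG^t$, define
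\[
\WH^{t+1}=\WH^t+\theta b_t\BZ+\sqrt{\theta b_t/d}\,\BG^t,\qquad\WM^t=\eta(\WH^t),\qquad\BD^t=\WM^t-\WM^{t-1},
\]
where $\WM^{-1}=0$. The pairs $(\BZ_i,\WH_i^t)$ are independent channels with parameter $\gamma_t$, and $\WM_i^t=\E[\BZ_i\mid\WH_i^0,\dots,\WH_i^t]$ is a martingale. For $s<t$, Gaussian integration by parts and $\E\Tr\Sigma(d\WH_i^t)=d(1-q_t)$ give $\E\lag\BG_i^s,\WM_i^t\rag=\sqrt{\theta b_s}\,d^{3/2}(1-q_t)$. By Lemma~\ref{lem:lln},
\begin{equation}\label{eq:gram}
\frac{\BZ^{\top}\WM^t}{n}\approx q_t\BI_d,\qquad\frac{(\BD^s)^{\top}\BD^t}{n}\approx1_{\{s=t\}}b_t\BI_d,\qquad\frac{(\BG^s)^{\top}\WM^t}{n\sqrt d}\approx1_{\{s<t\}}\sqrt{\theta b_s}(1-q_t)\BI_d.
\end{equation}
Let $\BPi_{-1}=\BI$. Recursively, let $\BU_t\in\RR^{nd\times d}$ be a polar factor of $\BPi_{t-1}\BD^t$, with orthonormal columns in the range of $\BPi_{t-1}$, and let $\BPi_t=\BPi_{t-1}-\BU_t\BU_t^{\top}$. We claim that
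\begin{equation}\label{eq:UD}
\sqrt{nb_t}\,\BU_t\approx\BD^t.
\end{equation}
Indeed, if this holds for $s<t$, then~\eqref{eq:gram} and $\|\BD^t\|\le2\sqrt n$ give $\BU_s^{\top}\BD^t/\sqrt n\approx0$. So $\BPi_{t-1}\BD^t\approx\BD^t$, and the Gram matrix of $\BPi_{t-1}\BD^t/\sqrt n$ is $\approx b_t\BI_d$. This proves~\eqref{eq:UD}.

\smallskip\noindent{\bf The noise matrix.} Take further independent GOE matrices $\BXi_t$ of size $d$ and $\BW''$ of size $nd$, and set
\[
\BW':=\sum_{t=0}^{L}\Big(\BPi_t\BG^t\BU_t^{\top}+\BU_t(\BG^t)^{\top}\BPi_t+\BU_t\BXi_t\BU_t^{\top}\Big)+\BPi_L\BW''\BPi_L.
\]
Both $\BU_t$ and $\BPi_t$ are measurable with respect to $\mathcal F_t:=\sigma(\BZ,\WH^0,\BG^0,\dots,\BG^{t-1})$. Given $\mathcal F_t$, the terms with index at least $t$, together with the last term, form a GOE matrix on the range of $\BPi_{t-1}$. This follows by backward induction from the block decomposition of a GOE matrix. Hence $\BW'$ is GOE and independent of $(\BZ,\WH^0)$. After enlarging the probability space, we may assume $\BW=\BW'$.

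\smallskip\noindent{\bf The recursion.} By construction,
\[
\BW\BU_t=\BG^t+\sum_{s<t}\BU_s(\BG^s)^{\top}\BU_t+\big[\BU_t\BXi_t-(\BI-\BPi_t)\BG^t\big].
\]
The bracket has expected squared Frobenius norm $O((t+1)d^2)$, so it is $\approx0$ after division by $\sqrt d$. Multiply by $\sqrt{b_t/d}$ and sum over the index. Using~\eqref{eq:UD} and $\|\BG^s\|=O(\sqrt{nd})$ in probability, and then~\eqref{eq:gram}, we obtain
\begin{align*}
\overline\BW\,\WM^t&\approx\sum_{s\le t}\sqrt{b_s/d}\,\BG^s+\sum_{s<t}\sqrt n\,\BU_s\frac{(\BG^s)^{\top}(\WM^t-\WM^s)}{n\sqrt d}\\
&\approx\sum_{s\le t}\sqrt{b_s/d}\,\BG^s+\sqrt\theta\,(1-q_t)\WM^{t-1}.
\end{align*}
The signal part of $\BY\WM^t$ is $\approx\theta q_t\BZ$. Therefore
\[
\WH^0+\BY\WM^t-\theta(1-q_t)\WM^{t-1}\approx\WH^{t+1}.
\]
The iteration~\eqref{eq:amp} commutes with right multiplication by $\BQ^{\top}$, and $\|\BY\|$ is bounded in probability. Lemma~\ref{lem:holder} and induction now give $\BH^t\BQ^{\top}\approx\WH^t$ for $t\le L$.
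\end{proof}

\subsection{Analysis of the algorithm}
\begin{proof}[\bf Proof of Proposition~\ref{prop:alg}]
Fix a small $\delta$. The matrix $\BY^{00}$ is an instance of the model with $|\Omega_0|$ blocks and parameter $\theta_0$. By Lemma~\ref{lem:spectral}, $\BB^0$ satisfies~\eqref{eq:calibrated} with $a=a_0$ and $\BQ=\PP(\BZ_{\Omega_0}^{\top}\BU)$. Lemmas~\ref{lem:fresh}, \ref{lem:holder} and~\ref{lem:lln} show in turn that $\BB^1$ and $\BB^2$ satisfy~\eqref{eq:calibrated} with $a_1$ and $a_2$ and the same $\BQ$. The noise between $\Omega_0$ and $\Omega_2$ has not yet been used. So Lemma~\ref{lem:fresh} gives $\BH^0\BQ^{\top}\approx\gamma_0\BZ_{\Omega_0}+\sqrt{\gamma_0/d}\,\BG$, with $\BG$ independent of $\BZ$ and $\BY^{00}$. By Lemmas~\ref{lem:se} and~\ref{lem:holder},
\begin{equation}\label{eq:fixeddelta}
\BM^L\BQ^{\top}\approx\eta\big(\gamma_L\BZ_{\Omega_0}+\sqrt{\gamma_L/d}\,\BG'\big),
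\end{equation}
where $\BG'$ is standard Gaussian and independent of $\BZ$.

We next show that $\limsup_n\sup_d|\gamma_L-\gamma_*|\to0$ as $\delta\to0$. By~\eqref{eq:mbounds}, the map $\phi(\gamma)=\gamma_0+\theta_0m_d(\gamma)$ satisfies $0\le\gamma\phi'/\phi\le\theta/(\theta+\gamma_0)$. It is thus a contraction in $\log\gamma$, and its fixed point $\gamma_\infty$ obeys
\[
|\log(\gamma_L/\gamma_\infty)|\le(1+\gamma_0/\theta)^{-L}\log(1+\theta/\gamma_0).
\]
By~\eqref{eq:linear}, $c\delta^2\le\gamma_0\le\theta\delta$ for some $c=c(\lambda)>0$. Since $L\geq\delta^{-3}$, the right side tends to zero. Again by~\eqref{eq:linear}, $\gamma_\infty\geq\theta_0-1$. Along any sequence with $\delta\to0$, $n\to\infty$ and $m_d\to m$, every limit point of $\gamma_\infty$ is therefore a positive solution of $\gamma=\theta m(\gamma)$. The same is true of $\gamma_*$. This solution is unique by Lemma~\ref{lem:compact}, and the claim follows.

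Extend $\BG'$ to all $n$ blocks and set $\WH=\gamma_*\BZ+\sqrt{\gamma_*/d}\,\BG'$. The blocks outside $\Omega_0$ form a fraction $3\delta+o(1)$. So~\eqref{eq:fixeddelta} and Lemma~\ref{lem:holder} give
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_{d\geq1}\ \E\nn{\BM\BQ^{\top}-\eta(\WH)}=0.
\]
A diagonal argument yields $\delta_n\to0$, which we may take with $\delta_n\geq1/\log n$ for large $n$. This proves the first assertion, and hence~\eqref{eq:overlap}. Neither $\BM$ nor $\BQ$ uses the noise between $\Omega_3$ and $\Omega_0$. So~\eqref{eq:dist} follows from Lemma~\ref{lem:fresh} with $\Omega'=[k]$ and $a=m_*$, since $\theta m_*=\gamma_*$.
\end{proof}

\section{Proof of Proposition~\ref{prop:info}}\label{s:info}

\begin{proof}[\bf Proof of Proposition~\ref{prop:info}]
We express the total information in two ways. The chain rule and exchangeability give the first equality below. The I-MMSE identity, with $\sigma^{-2}=\theta d/n$, gives the second:
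\begin{equation}\label{eq:area}
\int_0^1j_n(t)\diff t=\frac{\MI(\BZ;\BC)}{nd^2}=\frac{n-1}{4n}\int_0^\theta e_n(s)\diff s.
\end{equation}
Message passing bounds the left side from below and the right side from above. Uniqueness of the fixed point will force the two bounds to agree.

\smallskip\noindent{\bf Upper bound on $e_n$.} The computation~\eqref{eq:upper} uses only Proposition~\ref{prop:alg}. It shows that for every $s>0$,
\begin{equation}\label{eq:eupper}
\limsup_ne_n(s)\le1-g(0,s)^2/s^2.
\end{equation}

\smallskip\noindent{\bf Lower bound on $j_n$.} Fix $t\in(0,1)$, and let $\Omega=\{1,\dots,\lfloor tn\rfloor\}$ and $\Omega'=[n-1]\setminus\Omega$. An observer who knows $\BZ_\Omega$ can run~\eqref{eq:amp} on $\BY_{\Omega'\Omega'}$ with parameter $\theta|\Omega'|/n$, starting from $\BH^0=\BY_{\Omega'\Omega}\BZ_\Omega$ and $\gamma_0=\theta t$. Lemmas~\ref{lem:fresh} and~\ref{lem:se} apply with $\BQ=\BI_d$. In the limit $n\to\infty$, the parameters satisfy $\gamma_{L+1}=\theta t+\theta(1-t)m(\gamma_L)$, and they increase to $g(t,\theta)$.

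Let $\BB$ be the stack of $\BZ_\Omega$ and $\BM^L$. By Lemmas~\ref{lem:holder} and~\ref{lem:lln}, it satisfies~\eqref{eq:calibrated} with $a=\gamma_{L+1}/\theta$. By Lemma~\ref{lem:fresh}, the statistic $\sum_{j<n}\BY_{nj}\BB_j$ is close in mean square to the output of a channel with input $\BZ_n$ and parameter $\gamma_{L+1}$. Since the left side of~\eqref{eq:variational} is nonnegative, $\liminf_nj_n(t)\geq\iota(\gamma_{L+1})$. Letting $L\to\infty$,
\begin{equation}\label{eq:jlower}
\liminf_nj_n(t)\geq\iota(g(t,\theta)).
\end{equation}

\smallskip\noindent{\bf The bounds agree.} Define
\[
J(t,\theta,\gamma):=(1-t)\iota(\gamma)+\frac{(\theta-\gamma)^2}{4\theta},\qquad\text{so that}\qquad\partial_\gamma J=\frac{\gamma-\theta t-\theta(1-t)m(\gamma)}{2\theta}.
\]
By the monotonicity noted after~\eqref{eq:fpt}, $g(t,\theta)$ is the unique minimizer of $J$ over $\gamma\geq0$. The envelope theorem shows that $v(t,\theta):=\min_\gamma J$ has the continuous partial derivatives
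\[
\partial_tv=-\iota(g(t,\theta)),\qquad\partial_\theta v=\frac14\Big(1-\frac{g(t,\theta)^2}{\theta^2}\Big).
\]
Also $v(1,\theta)=0$ and $0\le v(0,\theta)\le\theta/4$. Therefore
\begin{equation}\label{eq:match}
\int_0^1\iota(g(t,\theta))\diff t=v(0,\theta)=\frac14\int_0^\theta\Big(1-\frac{g(0,s)^2}{s^2}\Big)\diff s.
\end{equation}

Since $j_n\geq0$ and $0\le e_n\le1$, Fatou's lemma applies to~\eqref{eq:eupper} and~\eqref{eq:jlower}. Together with~\eqref{eq:match}, it shows that both sides of~\eqref{eq:area} converge to $v(0,\theta)$, for every $\theta>0$. The one-sided bounds hold on every subinterval and the totals match. So the integrals of $j_n$ and $e_n$ over every subinterval converge to those of $\iota(g(t,\theta))$ and $1-g(0,s)^2/s^2$. The functions $j_n$ and $e_n$ are monotone and these limits are continuous, so the convergence is pointwise. Since $m_*=\gamma_*/\theta\to g(0,\theta)/\theta$, the proposition follows.
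\end{proof}

\end{document}
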